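# Rectifiability from the density square function in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a set of finite $\mathcal H^n$ measure in $\mathbb R^d$ is $n$-rectifiable if and only if its density square function is finite almost everywhere. This was known for $n=1$ (Tolsa), and for $n\ge2$ under the additional hypothesis of positive lower density (Tolsa–Toro). We remove that hypothesis by a restart argument resembling the one with which Hyde and Villa removed lower regularity from the Bishop–Jones theorem.

## 1. Introduction

Fix integers $1\le n<d$. For a Radon measure $\mu$ on $\mathbb R^d$, put
$$\Theta(x,r)=\frac{\mu(B(x,r))}{r^n},\qquad \Theta^*(x)=\limsup_{r\to0}\Theta(x,r),\qquad \Theta_*(x)=\liminf_{r\to0}\Theta(x,r).$$
Call $\mu$ *rectifiable* if $\mu\ll\mathcal H^n$ and $\mu$ is carried by countably many $n$-dimensional Lipschitz graphs. Preiss [P] proved that this holds exactly when $0<\Theta_*=\Theta^*<\infty$ almost everywhere. We study the square function condition
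$$\int_0^1|\Theta(x,r)-\Theta(x,2r)|^2\,\frac{dr}r<\infty. \tag{1}$$

### Previous results

* Chousionis, Garnett, Le and Tolsa [CGLT] proved that the Carleson measure version of (1) characterises uniform rectifiability among Ahlfors regular measures.
* Tolsa and Toro [TT] proved that rectifiable measures satisfy (1) a.e. They proved the converse **assuming $0<\Theta_*\le\Theta^*<\infty$ a.e.**
* Tolsa's memoir [T1] proves the converse assuming only $\Theta^*>0$ a.e., **for $n=1$**.

A set of finite $\mathcal H^n$ measure has positive upper density a.e., but its lower density may vanish a.e. These works therefore leave open whether (1) characterises rectifiable sets when $n\ge2$. The later criteria that I know, such as those using $\beta$-numbers, transport coefficients or Carleson's $\varepsilon$-function, assume closeness to planes or half-spaces and do not answer this question. To my knowledge it has remained open. This account of the literature is from memory.

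### New results

**Theorem 1.** *Let $1\le n<d$ and $\gamma>0$, and let $\mu$ be any Radon measure on $\mathbb R^d$. Then the restriction of $\mu$ to*
$$\Sigma=\Big\{x:\ \Theta^*(x)>0,\quad \int_0^1\big|\Theta(x,r)^\gamma-\Theta(x,2r)^\gamma\big|^2\,\frac{dr}r<\infty\Big\}$$
*is rectifiable.*

The case $\gamma=1$ settles the question.

**Corollary 2.**

1. *A Radon measure is rectifiable if and only if $\Theta^*>0$ and (1) hold a.e.*
2. *A Borel set $E$ with $\mathcal H^n(E)<\infty$ is $n$-rectifiable if and only if $\mathcal H^n|_E$ satisfies (1) a.e. If $E$ is purely unrectifiable, the integral in (1) is infinite a.e. on $E$.*
3. *For every Radon measure, $\lim_{r\to0}\Theta(x,r)$ exists and is finite at almost every point where (1) holds.*

The necessity statements are from [TT]. The rest follows from Theorem 1, the standard density theorems and differentiation of measures.

Lebesgue measure on $\mathbb R^d$ shows that $\Theta^*>0$ cannot be omitted. When $\gamma>1$ and $\Theta^*<\infty$, the hypothesis of Theorem 1 is weaker than (1), since it discounts scales of low density by the factor $\Theta(x,2r)^{2\gamma-2}$. That version appears to be new even for $n=1$.

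### Method and credit

Hyde and Villa [HV, §3] run a stopping time that builds a surface. When it stops at a degenerate scale, they do not try to show that this is rare. They restart, and prove that a size functional drops by a definite factor at each restart. The restarts are then summable, with no lower density hypothesis.

Our argument has a similar shape, with the functional $\int\Theta^{2\gamma}d\mu$, evaluated at the current stopping scale. Our drop comes from tilting. If the square function is negligible and the approximating planes tilt by $\tau$, the area grows by order $\tau^2$. The projected density keeps its mean and has variance only $O(\tau^4)$, so the true density must fall. As in [HV, §4], we pass between the measure and a graph by lifting cubes from the base plane.

The weight $\Theta^2\mu$ and the principle that bending lowers density come from Tolsa's work on $n=1$. Fourier analysis on a stopping-time graph goes back to David–Semmes and Léger. Using Preiss's theorem to propagate flatness follows [T2] and [CGLT].

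## 2. Notation and compactness

Balls are open. We normalise $\mathcal H^n$ so that the unit $n$-ball has measure 1. On $\mathbb R^n=\mathbb R^n\times\{0\}$ we denote this measure by $dp$ or $|\cdot|$. Write $x=(\Pi x,x^\perp)\in\mathbb R^n\times\mathbb R^{d-n}$ and
$$\mu_{x,r}(S)=r^{-n}\mu(x+rS),\qquad \Delta(x,r)=|\Theta(x,r)^\gamma-\Theta(x,2r)^\gamma|.$$
Convergence of measures is tested against $C_c(\mathbb R^d)$, and $\mathbf d$ is a fixed metric inducing it. Constants $C,c>0$ depend only on $n,d,\gamma$. An integral $\int_a^b$ with $a\ge b$ is zero.

A Borel set $E$ is *wild* for $\mu$ if $\mu(Z)=0$ for every Borel $Z\subset E$ such that $\mu|_Z$ is rectifiable. A measure $\nu\neq0$ is *uniform with density $\theta$* if $\nu(B(x,r))=\theta r^n$ for all $x\in\operatorname{supp}\nu$ and $r>0$.

Besides classical measure theory and harmonic analysis, the proof of Theorem 1 uses two published results.

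**(KP)** (Kirchheim–Preiss [KP].) *Suppose $\nu\ne0$ is Radon and $\nu(B(x,r))=\nu(B(y,r))$ for all $x,y\in\operatorname{supp}\nu$ and $r>0$. Then, for some integer $k$, $\nu$-almost every point has a neighbourhood in which $\nu$ is a constant multiple of $\mathcal H^k$ on an analytic $k$-dimensional submanifold.* We call such points *regular*.

**(P)** (Preiss [P]; see [DL, Chapter 6].) *There is $\varepsilon_P(n,d)>0$ with the following property. If $\nu$ is uniform with density 1, $0\in\operatorname{supp}\nu$, and*
$$R^{-n-2}\int_{B(0,R)}|y^\perp|^2\,d\nu(y)\le\varepsilon_P\quad\text{for all }R\ge1,$$
*then $\nu=\mathcal H^n|_L$ for a linear $n$-plane $L$.*

This is the theorem that a uniform measure is flat if its tangent measure at infinity is sufficiently close to flat.

**Lemma 3.** *Let $\mu_i$ be Radon measures and $E_i\ni0$ Borel sets. Suppose that $\sup_i\mu_i(B(0,1))<\infty$ and $\inf_i\mu_i(B(0,20))>0$. Suppose also that, for each fixed $R\ge10$,*
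$$\sup_{x\in E_i\cap B(0,R)}\int_{1/R}^R\Delta_{\mu_i}(x,r)^2\frac{dr}r\to0,\qquad \frac{\mu_i(B(0,R)\setminus E_i)}{1+\mu_i(B(0,2R))}\to0 .$$
*Then a subsequence converges to a uniform measure whose support contains $0$.*

*Proof.* Fix $k\ge5$. Since $0\in E_i$, there are $s_i\in[1,2]$ with $\sum_{|j|\le k}\Delta_{\mu_i}(0,2^js_i)^2\to0$. So the differences between the numbers $\Theta_{\mu_i}(0,2^js_i)^\gamma$, $|j|\le k$, tend to zero. The number with $j=-1$ is bounded above and the one with $j=5$ is bounded below, independently of $k$. Hence a subsequence converges to a measure $\nu$ with $\nu(B(0,r))$ comparable to $r^n$ for all $r$. It also follows that $\mu_i(B(0,R)\setminus E_i)\to0$ for every $R$.

Each $x\in\operatorname{supp}\nu$ is therefore a limit of points $x_i\in E_i$. For all but countably many $r$ we have $\Delta_{\mu_i}(x_i,r)\to\Delta_\nu(x,r)$. Fatou's lemma and left continuity give $\Theta_\nu(x,r)=\Theta_\nu(x,2r)$ for all $r>0$.

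If $x,y\in\operatorname{supp}\nu$ and $r<r'$, then for large $j$
$$\nu(B(y,r))=2^{-jn}\nu(B(y,2^jr))\le2^{-jn}\nu(B(x,2^jr'))=\nu(B(x,r')).$$
Letting $r\uparrow r'$ and using symmetry, we see that (KP) applies. The growth of $\nu$ forces the dimension in (KP) to be $n$. At a regular point, $\Theta_\nu(x,r)$ has a limit as $r\to0$. Being invariant under $r\mapsto r/2$, it is constant. ∎

## 3. Square functions on a Lipschitz graph

Fix a smooth function $\phi$ with $\phi=1$ on $[0,\frac14]$ and $\phi=0$ on $[\frac12,\infty)$. On $\mathbb R^d$ define
$$\psi(x)=\phi(|x|)-2^{-n}\phi(|x|/2),\qquad\psi_r(x)=r^{-n}\psi(x/r).$$
The function $\psi$ is smooth and radial, vanishes outside $B(0,1)$, and has integral zero on every linear $n$-plane. By Fubini's theorem,
$$\psi_r*\mu(x)=-\int_{1/4}^{1/2}\phi'(s)s^n\big(\Theta(x,sr)-\Theta(x,2sr)\big)\,ds. \tag{2}$$

Write $\|a_r\|_{(s,t)}=(\int_s^t|a_r|^2\,dr/r)^{1/2}$. For a function $u$ on $\mathbb R^n$, put
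$$Q_ru(p)=\int\psi_r(p-q)u(q)\,dq,\qquad Su(p)=\|Q_ru(p)\|_{(0,\infty)}.$$
Plancherel's theorem and Littlewood–Paley theory [S] give
$$\|Su\|_2=c\|u\|_2,\qquad\|Su\|_4\le C\|u\|_4. \tag{3}$$

**Lemma 4.** *Let $A:\mathbb R^n\to\mathbb R^{d-n}$ be compactly supported and $\lambda$-Lipschitz, with $\lambda\le1$. Put $\Gamma(p)=(p,A(p))$ and*
$$Q_r^\Gamma u(p)=\int\psi_r(\Gamma(p)-\Gamma(q))u(q)\,dq.$$

*(a) For bounded, compactly supported $u$,*
$$\|(Q_r^\Gamma-Q_r)u\|_{L^2(dp\,dr/r)}\le C\lambda\|\nabla A\|_2\|u\|_\infty+C\lambda^2\|u\|_2 .$$

*(b) For a finite signed measure $\sigma$ on $\mathbb R^d$, put $S^\Gamma\sigma(p)=\|\psi_r*\sigma(\Gamma(p))\|_{(0,\infty)}$. Then $|\{S^\Gamma\sigma>s\}|\le C\|\sigma\|/s$ for all $s>0$.*

*Proof.* For a map $V$ on $\mathbb R^n$ with $\nabla V\in L^2$, let $M_V(p,r)$ be the mean of $\nabla V$ on $B(p,r)$, and set
$$\Omega_V(p,r)^2=\int_{|z|<1}\Big|\frac{V(p+rz)-V(p)}r-M_V(p,r)z\Big|^2dz .$$
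For fixed $z$, the Fourier transform in $p$ of the expression inside the absolute value is bounded by $C\min(r|\xi|,(r|\xi|)^{-1})|\widehat{\nabla V}(\xi)|$. This gives Dorronsoro's estimate
$$\iint\Omega_V^2\,dp\,\frac{dr}r\le C\|\nabla V\|_2^2. \tag{4}$$

(a) We have
$$Q^\Gamma_ru(p)=\int_{|z|<1}\psi\Big(z,\frac{A(p+rz)-A(p)}r\Big)u(p+rz)\,dz.$$
Let $M=M_A(p,r)$. Since $|\nabla_w\psi(z,w)|\le C|w|$, replacing the second argument of $\psi$ by $Mz$ causes an error of at most $C\lambda\|u\|_\infty\Omega_A(p,r)$.

The kernel $k(z)=\psi(z,Mz)-\psi(z,0)$ has integral zero. Since $\psi$ is a smooth function of $|z|^2+|w|^2$, we also have $\|\nabla k\|_\infty\le C\lambda^2$. Let $V$ be the gradient of the Newtonian potential of $u$, so that $\operatorname{div}V=u$ and $\|\nabla V\|_2=\|u\|_2$. Integration by parts, using $\int k=0$, gives
$$\Big|\int k(z)u(p+rz)\,dz\Big|\le C\lambda^2\Omega_V(p,r).$$
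Now apply (4) to $A$ and $V$.

(b) The same replacement shows $|Q^\Gamma_r1|\le C\Omega_A$. Applying (4) to cutoffs of $A-A(p_0)$ shows that $|Q_r^\Gamma1|^2\,dp\,dr/r$ is a Carleson measure. The kernel of $Q^\Gamma_r$ is supported in $|p-q|\le r$, is bounded by $Cr^{-n}$, and is $Cr^{-n-1}$-Lipschitz. Under these conditions, the $T(1)$ theorem for square functions [CJ] says that $Q^\Gamma:L^2(dp)\to L^2(dp\,dr/r)$ is bounded. Moreover,
$$\|\psi_r(x)\|_{(0,\infty)}\le C|x|^{-n},\qquad\|\nabla\psi_r(x)\|_{(0,\infty)}\le C|x|^{-n-1}. \tag{5}$$
Vector-valued Calderón–Zygmund theory [S] now gives (b) for $\sigma=\Gamma_\#(u\,dp)$ with $u\in L^1$. Mollification and Fatou's lemma extend it to all $\sigma$ carried by the graph.

For $y$ at distance $t>0$ from the graph, let $\sigma_y$ be the image under $\Gamma$ of the uniform probability measure on $B(\Pi y,t)\subset\mathbb R^n$. It is supported within $Ct$ of $y$. We claim that
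$$\|S^\Gamma(\delta_y-\sigma_y)\|_1\le C.$$
On $B(\Pi y,C't)$, with $C'$ a large constant, use the first bound in (5) for $\delta_y$, and Cauchy–Schwarz with the $L^2$ bound for $\sigma_y$. Outside that ball, use cancellation and the second bound in (5). This proves the claim.

Replacing the part of $\sigma$ off the graph by $\int\sigma_y\,d\sigma(y)$ therefore changes $S^\Gamma\sigma$ by at most $C\|\sigma\|$ in $L^1$. This proves (b). ∎

## 4. Tilting lowers the density

Put $N=2^{n+1}$. For $Y\subset\mathbb R^d$, a *$Y$-profile* for $\mu$ is a function
$$D(x)=\min_{1\le k\le m}\big(t_k+|x-y_k|\big),$$
where $y_k\in Y$, $0<t_k\le\frac12$, and $\Theta(y_k,r)\le N$ for all $r\in[t_k,1]$. Profiles are positive and 1-Lipschitz. If $r\ge D(x)$, then $B(x,r)\subset B(y_k,2r)$ for a minimising $k$. Hence
$$\Theta(x,r)\le2^nN\quad\text{when }D(x)\le r\le\tfrac12. \tag{6}$$

Let $H_Y$ be the infimum of all $Y$-profiles, with $H_Y=\infty$ if there are none. If there are any, $H_Y$ is a decreasing limit of profiles, because the allowed pairs $(y,t)$ have a countable dense subset.

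Let $I_0=[0,1)^n$ and $T=\{x:\Pi x\in I_0,\ |x^\perp|<1\}$. Let $T^+$ be the 1-neighbourhood of $T$.

**Proposition 5.** *There are $\varepsilon,c_0>0$, depending only on $n,d,\gamma$, with the following property. Suppose $E$ is wild for $\mu$, and*
$$\mathbf d(\mu,\mathcal H^n|_{\mathbb R^n})\le\varepsilon,\qquad\mu(T^+\setminus E)\le\varepsilon,\qquad\sup_{x\in E}\int_{\varepsilon H_T(x)}^1\Delta(x,r)^2\frac{dr}r\le\varepsilon .$$
*Then some $T$-profile $D$ satisfies*
$$\int_T\big(\Theta(x,D(x))^{2\gamma}-1\big)\,d\mu(x)\le-c_0.$$

*Proof.* Fix a small $\tau>0$. Consider any sequence $(\mu_i,E_i)$ satisfying the hypotheses with $\varepsilon=\varepsilon_i\to0$. We construct profiles $D_i$ with
$$\limsup_i\int_T\big(\Theta_{\mu_i}(x,D_i(x))^{2\gamma}-1\big)\,d\mu_i\le C\tau^4-c\tau^2. \tag{7}$$
For $\tau=\tau(n,d,\gamma)$ small enough, this proves the proposition by contradiction.

We drop the index $i$ and always take it large. The notation $o(1)$ refers to $i\to\infty$ and is uniform in points, scales and cubes. Its rate may depend on $\tau$ and on the parameter $\delta$ introduced in Step 4. The constants $C,c$ depend on neither.

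### Step 1. Stopping heights

By weak convergence and the Besicovitch maximal inequality, there is a Borel set $X\subset T\cap E$ with $\mu(T\setminus X)=o(1)$ such that
$$|x^\perp|=o(1),\qquad\mu(B(x,r)\setminus E)\le o(1)\,\mu(B(x,r))\qquad(x\in X,\ 0<r\le1). \tag{8}$$
Define
$$e(x,r)=r^{-n-2}\int_{B(x,r)}|y^\perp-x^\perp|^2\,d\mu(y).$$
For $x\in X$, let $h(x)$ be the largest $r\in\{1,\frac12,\frac14,\dots\}$ for which
$$e(x,r)>\tau^2\quad\text{or}\quad\Theta(x,r)\notin[\tfrac12,2]. \tag{9}$$
Set $h(x)=0$ if there is no such $r$. The function $h$ is Borel, and weak convergence gives $\sup_Xh=o(1)$.

Comparison with the next larger dyadic radius shows that, for $r>0$,
$$\Theta(x,r)\le N,\qquad e(x,r)\le C\tau^2\qquad(x\in X,\ h(x)\le r\le1). \tag{10}$$
Consequently, for all $y\in\mathbb R^d$,
$$H_T(y)\le r+|y-x|\qquad(x\in X,\ h(x)\le r\le\tfrac12). \tag{11}$$

### Step 2. Flatness down to the stopping height

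Let $\mathcal P$ be the compact family of measures $\theta\mathcal H^n|_L$, where $\theta\in[\frac12,2]$ and $L$ is the graph of a linear map $\mathbb R^n\to\mathbb R^{d-n}$ of norm at most $C_1\tau$. For a suitable $C_1=C_1(n,d)$, we claim that
$$\mathbf d(\mu_{x,r},\mathcal P)=o(1)\qquad(x\in X,\ r>0,\ h(x)\le r\le\operatorname{diam}T). \tag{12}$$

It suffices to show that any sequence of such blow-ups, taken at $(x_i,r_i)$, has a subsequence converging to a member of $\mathcal P$. If $r_i\not\to0$, this follows from $\mu_i\to\mathcal H^n|_{\mathbb R^n}$ and (8).

If $r_i\to0$, we may replace $r_i$ by the dyadic number in $(r_i,2r_i]$, because $\mathcal P$ is dilation invariant. Then (9) fails at $(x_i,r_i)$. By (8), (11) and the square function hypothesis, Lemma 3 applies to the blow-ups and the sets $(E_i-x_i)/r_i$. The limit $\nu$ is uniform with density in $[\frac12,2]$, and its support contains $0$. By (10), $e_\nu(0,R)\le C\tau^2$ for all $R\ge1$. For small $\tau$, (P) shows that $\nu$ is flat, and the bound at $R=1$ bounds its slope by $C_1\tau$. This proves (12).

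Below, "by flatness" refers to (12) together with convergence of masses and integrals on balls and boxes whose boundaries are null for the limit. Uniformity always follows by passing to subsequences as above.

Suppose $x,y\in X$, $h(x),h(y)\le r\le\operatorname{diam}T$ and $|x-y|\le Cr$. If $\theta\mathcal H^n|_L\in\mathcal P$ is nearest to $\mu_{x,r}$, then
$$\operatorname{dist}(y,x+L)=o(1)\,r. \tag{13}$$
Indeed, limits of $\mu_{x,r}$ and $\mu_{y,r}$ differ by the translation $\lim(y-x)/r$, and by (12) both are carried by planes through $0$.

Taking $r=\max(|x-y|,h(x),h(y))$ and absorbing the term $o(1)|x-y|$, we get
$$|x^\perp-y^\perp|\le2C_1\tau|\Pi x-\Pi y|+\zeta\big(h(x)+h(y)\big)\qquad(x,y\in X), \tag{14}$$
where $\zeta=o(1)$.

### Step 3. The graph and the stopping cubes

By (14), the set $Z=\{x\in X:h(x)=0\}$ lies on a Lipschitz graph. By (10), $\mu|_Z\ll\mathcal H^n$. Since $E$ is wild, $\mu(Z)=0$. After removing a further set of measure $o(1)$ from $X$, we may assume $\inf_Xh>0$.

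Define $A$ coordinatewise by
$$A_k(p)=\inf_{x\in X}\big(x_k^\perp+\zeta h(x)+2C_1\tau|p-\Pi x|\big).$$
This map is $C\tau$-Lipschitz, and (14) gives
$$|x^\perp-A(\Pi x)|\le o(1)\,h(x)\qquad(x\in X). \tag{15}$$
In particular $|A|\le C\tau$ on $3I_0$. Multiply $A$ by a fixed cutoff that equals 1 on $I_0$ and is supported in $3I_0$. Then (15) still holds, and
$$\|A\|_\infty+\|\nabla A\|_\infty+\|\nabla A\|_2\le C\tau.$$
Put $\Gamma(p)=(p,A(p))$.

For $x\in X$, let $I(x)$ be the half-open dyadic cube of side $h(x)$ containing $\Pi x$. Let $\mathcal I$ be the finite, disjoint family of maximal such cubes. For $I\in\mathcal I$, with side length $\ell(I)$, choose $x_I\in X$ with $I(x_I)=I$. Set
$$T_I=\{x:\Pi x\in I,\ |x^\perp-x_I^\perp|<\ell(I)\},\qquad f_I=\frac{\mu(T_I)}{|I|},\qquad f=\sum_{I\in\mathcal I}f_I1_I .$$
If $x\in X$ and $\Pi x\in I$, then $h(x)\le\ell(I)$ by maximality, so $x\in T_I$ by (14). Thus $X\subset\bigcup T_I\subset T$. Since $\max\ell(I)=o(1)$, it follows that
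$$f\,dp\to1_{I_0}\,dp. \tag{16}$$

Let $\theta_I\mathcal H^n|_{L_I}\in\mathcal P$ be nearest to $\mu_{x_I,\ell(I)}$. Write $L_I$ as the graph of $M_I$, and put $J_I=\det(\mathrm{Id}+M_I^{\mathsf T}M_I)^{1/2}$. By flatness,
$$f_I=\theta_IJ_I+o(1),\qquad1\le J_I\le1+C\tau^2,\qquad\tfrac13\le f_I\le3. \tag{17}$$
Flatness also gives $\Theta(x_I,\ell(I))=\theta_I+o(1)$ and $e(x_I,\ell(I))\le2\|M_I\|^2+o(1)$. Since (9) holds at $(x_I,\ell(I))$, each $I\in\mathcal I$ satisfies
$$J_I^2\ge1+\tau^2/4\qquad\text{or}\qquad|f_I-1|\ge\tfrac14. \tag{18}$$

We also have
$$\Big|I_0\setminus\bigcup_{I\in\mathcal I}I\Big|=o(1). \tag{19}$$
To see this, let $p$ be an uncovered point. Since $\inf h>0$, small dyadic cubes containing $p$ miss $\Pi X$. Let $R\subsetneq I_0$ be the largest such cube. Its parent contains $\Pi x$ for some $x\in X$, and $h(x)\le\ell(R)$, since otherwise $p\in I(x)$. Flatness at $(x,\ell(R))$ gives $\mu(T\cap\Pi^{-1}R)\ge|R|/3$. The sets $T\cap\Pi^{-1}R$ are disjoint and miss $X$, which proves (19).

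### Step 4. The projected density is nearly constant

Let $u=f-1_{I_0}$. We prove that
$$\limsup_i\|u\|_2\le C\tau^2. \tag{20}$$

Fix a small negative power $\delta$ of 2. Divide each $I\in\mathcal I$ into dyadic cubes $P$ of side $\delta^2\ell(I)$. By flatness,
$$\mu(T_I\cap\Pi^{-1}P)=(f_I+o(1))|P|. \tag{21}$$
Put $X_P=X\cap\Pi^{-1}P$. Call $P\subset I$ *inner* if $\operatorname{dist}(P,\mathbb R^n\setminus I)\ge\delta\ell(I)$ and $X_P\ne\emptyset$. The cubes failing the first condition have total measure at most $C\delta$. By (21), those failing the second have total measure $o(1)$.

Let $X^\circ$ be the union of the sets $X_P$ over inner $P$. Let $F$ be the set of points of inner cubes at distance more than $\delta$ from $\partial I_0$. By (19) and (21),
$$\mu(T\setminus X^\circ)+|I_0\setminus F|\le C\delta. \tag{22}$$

From now on $P$ ranges over inner cubes. Define
$$g=\sum_P\frac{\mu(X_P)}{|P|}1_P,\qquad b_P=\mu|_{X_P}-\Gamma_\#(g1_P\,dp),\qquad\sigma=\mu|_{T\setminus X^\circ}+\Gamma_\#((g-f)\,dp).$$
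By (21), $g\le f+o(1)$ on $I_0$, and by (22), $\int(f-g)\le C\delta$. Hence $\|\sigma\|\le C\delta$. Each $b_P$ has total mass zero and variation at most $C|P|$. By (15), it is carried by a subset of $\Pi^{-1}P$ of diameter at most $C\ell(P)$. By construction,
$$\Gamma_\#(f\,dp)=\mu|_T-\sigma-\sum_Pb_P .$$

Fix $p\in F$, and let $I\in\mathcal I$ contain it. For $r<\delta\ell(I)$ we have $Q_ru(p)=0$, because $u$ is constant on $I$. For $\delta\ell(I)\le r\le\delta$ we have $Q_r1_{I_0}(p)=0$ and $B(\Gamma(p),r)\subset T$. Therefore
$$Q_ru(p)=(Q_r-Q^\Gamma_r)f(p)+\psi_r*\mu(\Gamma(p))-\psi_r*\sigma(\Gamma(p))-\sum_P\psi_r*b_P(\Gamma(p)). \tag{23}$$
We estimate the norm $\|\cdot\|_{(\delta\ell(I),\delta)}$ of each term, as a function of $p\in F$.

*First term.* By Lemma 4(a), this function has $L^2$ norm at most $C\tau^2$.

*Second term.* Choose $x\in X$ lying over the inner cube that contains $p$. Then $|x-\Gamma(p)|\le C\delta^2\ell(I)$, and $H_T(x)\le\ell(I)$ by (11). By flatness, $\frac13\le\Theta(x,r)\le3$ for $\delta\ell(I)/4\le r\le1$. On this range, differences of $\Theta$ are comparable to differences of $\Theta^\gamma$. So (2) and the square function hypothesis give
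$$\|\psi_r*\mu(x)\|_{(\delta\ell(I),\delta)}=o(1).$$
The same density bound gives
$$|\psi_r*\mu(x)-\psi_r*\mu(\Gamma(p))|\le C\delta^2\ell(I)/r.$$
Hence the second function is at most $C\delta$ everywhere on $F$.

*Third term.* By Lemma 4(b), this function is at most $\sqrt\delta$ outside a set of measure $C\sqrt\delta$.

*Fourth term.* Let $P$ be an inner cube of $I'\in\mathcal I$. Cancellation gives
$$|\psi_r*b_P(\Gamma(p))|\le C|P|\,\ell(P)\,r^{-n-1}1_{\{r\ge\operatorname{dist}(p,P)\}}.$$
Only radii $r\ge\delta\ell(I')$ contribute. This is clear if $I'=I$, and otherwise $\operatorname{dist}(p,P)\ge\delta\ell(I')$. Thus the norm in $r$ of this summand is at most
$$C|P|\,\ell(P)\big(\delta\ell(I')+\operatorname{dist}(p,P)\big)^{-n-1}.$$
Its integral in $p$ is at most $C|P|\ell(P)/(\delta\ell(I'))=C\delta|P|$. Summing over $P$, the fourth function has $L^1$ norm at most $C\delta$. It is therefore at most $\sqrt\delta$ outside a set of measure $C\sqrt\delta$.

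The function $\|Q_ru\|_{(0,\delta)}$ vanishes outside the $\delta$-neighbourhood of $I_0$. Together with (22) and the four estimates, this shows that outside a subset of $\mathbb R^n$ of measure $C\sqrt\delta$,
$$\|Q_ru(p)\|_{(0,\delta)}\le\|(Q_r-Q_r^\Gamma)f(p)\|_{(0,\infty)}+C\sqrt\delta\,1_{I_0}(p).$$
Since $|u|\le2\cdot1_{I_0}$, the $L^4$ bound in (3) and Hölder's inequality show that the exceptional set contributes at most $C\delta^{1/8}$ to the $L^2$ norm.

It remains to treat $r\ge\delta$. By (16), $\hat u\to0$ pointwise and boundedly. The function $\xi\mapsto\int_\delta^\infty|\widehat{\psi|_{\mathbb R^n}}(r\xi)|^2\,dr/r$ is integrable. Plancherel's theorem and dominated convergence give $\int_\delta^\infty\|Q_ru\|_2^2\,dr/r=o(1)$.

By (3), we conclude that $\limsup_i\|u\|_2\le C\tau^2+C\delta^{1/8}$. Since $u$ does not depend on $\delta$, (20) follows.

### Step 5. The drop

By (10), the function
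$$D(x)=\min_{I\in\mathcal I}\big(\ell(I)+|x-x_I|\big)$$
is a $T$-profile. By (6) and weak convergence, $\Theta(x,D(x))\le C$ on $T$.

If $x\in X^\circ\cap T_I$, then $\delta\ell(I)\le D(x)\le C\ell(I)$. Flatness and (13) give $\Theta(x,D(x))=\theta_I+o(1)$. By (17) and (22),
$$\int_T\big(\Theta(x,D(x))^{2\gamma}-1\big)\,d\mu\le\sum_I\big(f_I^{1+2\gamma}J_I^{-2\gamma}-f_I\big)|I|+C\delta+o(1).$$
Taylor's formula and (18) give
$$f_I^{1+2\gamma}J_I^{-2\gamma}-f_I\le2\gamma(f_I-1)+C(f_I-1)^2-c\tau^2 .$$
In the first case of (18), use $J_I^{-2\gamma}\le1-c\tau^2$. In the second, use $J_I\ge1$ and $\tau^2\le16(f_I-1)^2$.

Multiply by $|I|$ and sum. The linear terms total $o(1)$ by (16) and (19). The quadratic terms total at most $C\tau^4+o(1)$ by (20). Finally, $\sum|I|=|I_0|-o(1)$. Letting $i\to\infty$ and then $\delta\to0$ proves (7). ∎

## 5. One restart

The next lemma makes no flatness assumption. It says that a stopping scale can always be lowered in such a way that either the square function pays for the step or the functional drops.

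Given a Borel set $G$, define a measure on $\mathbb R^d\times(0,\infty)$ by
$$d\omega=1_G(x)\,\Delta(x,r)^2\,d\mu(x)\,\frac{dr}r .$$

**Lemma 6.** *There is $\eta=\eta(n,d,\gamma)\in(0,1)$ with the following property. Suppose that:*

* *$\mu(B(0,10))=1$ and $G$ is wild for $\mu$;*
* *for some $z\in B(0,2)$, we have $\mu(B(z,r)\setminus G)\le\eta\,\mu(B(z,r))$ for all $r\le1/\eta$;*
* *$\rho$ is positive and continuous, with $1-|x|\le\rho(x)\le1+|x|/2$.*

*Then there is a positive 1-Lipschitz function $D$ such that, with*
$$U_D=G\cap\{D<\rho\},\qquad W_D=\{(x,r):|x|<1/\eta,\ \eta D(x)\le r\le1/\eta\},$$
*the following hold.*

*(i) $D(0)\le\frac9{10}$ and $D(x)\ge|x|-\frac14$ for all $x$.*

*(ii) $\Theta(x,r)\le2^nN$ whenever $D(x)\le r\le\rho(x)$.*

*(iii) Either $\omega(W_D)\ge\eta\,\mu(U_D)$, or*
$$\int_{U_D}\big(\Theta(x,D(x))^{2\gamma}-\Theta(x,\rho(x))^{2\gamma}\big)\,d\mu\le-\eta\,\mu(U_D).$$

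*Proof.* If (i) holds, then on $\{D\le\rho\}$ we have
$$|x|\le\tfrac52,\qquad\tfrac38\le\rho(x)\le\tfrac94. \tag{24}$$
Thus $\mu(U_D)\le1$, and (ii) is automatic for $r\ge\frac12$. Put $B=B(0,\frac14)$. By (6), every $B$-profile satisfies (i) and (ii). So does $D^0(x)=\frac9{10}+|x|$.

Suppose the lemma fails for a sequence $\eta_i\to0$, with data $\mu_i,G_i,z_i,\rho_i$. Then both alternatives in (iii) fail for $D^0$ and for every $B$-profile.

*A uniform limit.* Let
$$E_i=\Big\{x\in G_i\cap B(0,1/\eta_i):\int_{\eta_iD^0(x)}^{1/\eta_i}\Delta_{\mu_i}(x,r)^2\frac{dr}r\le\sqrt{\eta_i}\Big\}.$$
We have $U_{D^0}\subset B(0,\frac15)$ and $\omega_i(W_{D^0})<\eta_i\mu_i(U_{D^0})\le\eta_i$. Hence $E_i$ contains a point $y_i\in B(0,\frac15)$, and
$$\mu_i\big(G_i\cap B(0,1/\eta_i)\setminus E_i\big)\le\sqrt{\eta_i}.$$
Also $\mu_i(B(y_i,1))\le1\le\mu_i(B(y_i,20))$. For $R\ge10$ we have $B(y_i,R)\subset B(z_i,R+3)\subset B(y_i,2R)$, so the hypothesis at $z_i$ controls the mass outside $G_i$. Thus Lemma 3 applies after translating $y_i$ to the origin.

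Along a subsequence, $\mu_i\to\nu$, where $\nu$ is uniform with some density $\theta\in(0,1]$ and $\nu(B)>0$. Moreover, $\mu_i(B(0,R)\setminus G_i)\to0$ for every $R$.

*A flat piece.* Every $B$-profile $D$ has $\omega_i(W_D)\le\eta_i$. Such profiles exist, for example $\frac12+|x|$. Write $H_i$ for their infimum. By monotone convergence, $\omega_i(W_{H_i})\le\eta_i$. Define $E_i'$ as we defined $E_i$, with $H_i$ in place of $D^0$. Then $\mu_i(B(0,R)\setminus E_i')\to0$ for every $R$.

Choose a regular point $a\in B$ of $\nu$, and rotate so that its tangent plane is parallel to $\mathbb R^n$. Let $\varepsilon$ be as in Proposition 5. Fix $s>0$ so small that $T'=a+sT$ satisfies
$$T'\subset B,\qquad s(1+\operatorname{diam}T)<\tfrac34,\qquad\nu(\partial T')=0,\qquad\mathbf d(\theta^{-1}\nu_{a,s},\mathcal H^n|_{\mathbb R^n})<\varepsilon .$$
This is possible because, near $a$, the measure $\nu$ is $\theta$ times area on a smooth graph over its tangent plane.

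Put $\tilde\mu_i=\theta^{-1}(\mu_i)_{a,s}$. Every closed ball of radius $r$ has $\nu$-measure at most $(2r)^n$. Hence, for large $i$, we have $\Theta_{\mu_i}(y,r)\le N$ for all $y\in B$ and $r\in[s,1]$. Since $\theta\le1$, every $T$-profile $\tilde D$ for $\tilde\mu_i$ therefore gives a $B$-profile $s\tilde D((\cdot-a)/s)$ for $\mu_i$.

In particular, $H_i(a+sx)\le s\tilde H_T(x)$, where $\tilde H_T$ refers to $\tilde\mu_i$. So for large $i$, the measure $\tilde\mu_i$ and the wild set $(E_i'-a)/s$ satisfy all the hypotheses of Proposition 5. We obtain $B$-profiles $D_i$, with all their centres in $T'$, such that
$$\int_{T'}\big(\Theta_{\mu_i}(x,D_i(x))^{2\gamma}-\theta^{2\gamma}\big)\,d\mu_i\le-c_0\theta^{1+2\gamma}s^n. \tag{25}$$
Our choice of $s$ ensures $T'\subset\{D_i<\rho_i\}$.

*The remaining terms.* Since $\nu$ is uniform, for each fixed $\kappa>0$,
$$\sup_{\kappa\le r\le3}|\Theta_{\mu_i}(x,r)-\theta|\to0\quad\text{in }\mu_i\text{-measure on }B(0,3). \tag{26}$$
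Indeed, this convergence holds along every sequence of points tending to a point of $\operatorname{supp}\nu$. The mass in $B(0,3)$ outside any fixed neighbourhood of that support tends to zero.

On $\{D_i<\rho_i\}$, both densities in (iii) are bounded by (ii). By (24) and (26), we may replace $\Theta_{\mu_i}(x,\rho_i(x))$ by $\theta$, with error $o(1)$ in the integral. Outside $T'$ we may do the same for $\Theta_{\mu_i}(x,D_i(x))$, because $D_i\ge\operatorname{dist}(\cdot,T')$ and $\nu(\partial T')=0$. The complement of $G_i$ contributes $o(1)$.

By (25), the integral in (iii) is therefore at most $-c_0\theta^{1+2\gamma}s^n+o(1)$. Since $\eta_i\mu_i(U_{D_i})\to0$, the second alternative in (iii) holds for large $i$. This is a contradiction. ∎

By (ii), either alternative in (iii) implies
$$\eta\,\mu(U_D)+\int_{U_D}\big(\Theta(x,D(x))^{2\gamma}-\Theta(x,\rho(x))^{2\gamma}\big)\,d\mu\le C\eta^{-1}\omega(W_D). \tag{27}$$

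## 6. Proof of Theorem 1

The set $\Sigma$ is Borel. Suppose $\mu|_\Sigma$ is not rectifiable. By exhausting its rectifiable pieces and then passing to a subset, we find a bounded wild set $G\subset\Sigma$ with
$$\mu(G)>0,\qquad\omega\big(\mathbb R^d\times(0,1]\big)=\int_G\int_0^1\Delta(x,r)^2\,\frac{dr}r\,d\mu(x)<\infty .$$
Let $\eta$ be as in Lemma 6. By differentiation of measures and Egorov's theorem, there are a compact set $K\subset G$ with $\mu(K)>0$ and a number $r_*\in(0,\eta]$ such that
$$\mu(B(z,r)\setminus G)\le\eta\,\mu(B(z,r))\qquad(z\in K,\ r\le r_*/\eta).$$
We show that $\Theta^*=0$ a.e. on $K$, contradicting $K\subset\Sigma$.

**The iteration.** We construct a decreasing sequence of positive 1-Lipschitz functions, starting with $\rho_0\equiv r_*$. Given $\rho_j$, choose $x_j\in\mathbb R^d$ maximising
$$\rho_j-\tfrac12\operatorname{dist}(\cdot,K),$$
and put $r_j=\rho_j(x_j)$. Maximality and the Lipschitz property give
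$$\operatorname{dist}(x_j,K)<2r_j,\qquad\max_K\rho_j\le r_j,\qquad r_j-|x-x_j|\le\rho_j(x)\le r_j+\tfrac12|x-x_j|. \tag{28}$$

Let $\theta_j=r_j^{-n}\mu(B(x_j,10r_j))$. This is positive, since $K\subset\operatorname{supp}\mu$. Apply Lemma 6 to $\theta_j^{-1}\mu_{x_j,r_j}$, with $G$ and $\rho_j$ rescaled accordingly. Scaling back gives a positive 1-Lipschitz function $D_j$. Put
$$\rho_{j+1}=\min(\rho_j,D_j),\qquad U_j=G\cap\{D_j<\rho_j\},\qquad\Phi_j=\int_G\Theta(x,\rho_j(x))^{2\gamma}\,d\mu,$$
$$W_j=\{(x,r):|x-x_j|<r_j/\eta,\ \eta D_j(x)\le r\le r_j/\eta\}.$$
Each $\Phi_j$ is finite, and $W_j\subset\mathbb R^d\times(0,1]$. Statements (i), (ii) and (27) become
$$D_j(x_j)\le\tfrac9{10}r_j,\qquad D_j(x)\ge|x-x_j|-\tfrac14r_j, \tag{29}$$
$$\Theta(x,r)\le C\theta_j\quad\text{if }D_j(x)\le r\le\rho_j(x), \tag{30}$$
$$\eta\,\theta_j^{2\gamma}\mu(U_j)+\Phi_{j+1}-\Phi_j\le C\eta^{-1}\omega(W_j). \tag{31}$$

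**The scales tend to zero.** If $l>k$, then $r_l\le D_k(x_l)\le\frac9{10}r_k+|x_l-x_k|$. Hence
$$|x_l-x_k|+|r_l-r_k|\ge r_k/10. \tag{32}$$
The pairs $(x_j,r_j)$ lie in a bounded set, so (32) forces $r_j\to0$. By (28), $\rho_j\to0$ on $K$.

**The sets $W_j$ have bounded overlap.** Fix $(x,r)$, and let $j$ be the first index with $(x,r)\in W_j$. Suppose also that $(x,r)\in W_k$ with $k>j$. Then $\rho_k(x)\le D_j(x)\le r/\eta$. By (29), $|x-x_k|\le r/\eta+r_k/4$. Therefore
$$r_k\le\rho_k(x)+|x-x_k|\le2r/\eta+r_k/4 .$$
Together with $r\le r_k/\eta$, this gives
$$\eta r\le r_k\le3r/\eta,\qquad|x-x_k|\le2r/\eta.$$
By (32), the number of such $k$ is bounded in terms of $\eta$ and $d$.

**Conclusion.** Sum (31) over $j$. Since $\Phi_j\ge0$ and the overlap is bounded,
$$\sum_j\theta_j^{2\gamma}\mu(U_j)\le C\Big(\Phi_0+\omega\big(\mathbb R^d\times(0,1]\big)\Big)<\infty .$$
Hence $\sum_{j:\,x\in U_j}\theta_j^{2\gamma}<\infty$ for almost every $x\in K$. Fix such a point.

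For each $r\in(0,r_*]$ there is an index $j(r)$ with
$$\rho_{j(r)+1}(x)<r\le\rho_{j(r)}(x).$$
Then $x\in U_{j(r)}$, and (30) gives $\Theta(x,r)\le C\theta_{j(r)}$. Every $\rho_j(x)$ is positive, so $j(r)\to\infty$ as $r\to0$. The terms of a convergent series tend to zero, and therefore $\Theta(x,r)\to0$.

Thus $\Theta^*=0$ a.e. on $K$, which is the required contradiction. ∎

## References

[CGLT] V. Chousionis, J. Garnett, T. Le, X. Tolsa, *Square functions and uniform rectifiability*, Trans. Amer. Math. Soc. 368 (2016).

[CJ] M. Christ, J.-L. Journé, *Polynomial growth estimates for multilinear singular integral operators*, Acta Math. 159 (1987).

[DL] C. De Lellis, *Rectifiable Sets, Densities and Tangent Measures*, EMS, 2008.

[HV] M. Hyde, M. Villa, *Cone and paraboloid points of arbitrary subsets of Euclidean space*, arXiv, 2021.

[KP] B. Kirchheim, D. Preiss, *Uniformly distributed measures in Euclidean spaces*, Math. Scand. 90 (2002).

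[P] D. Preiss, *Geometry of measures in $\mathbb R^n$: distribution, rectifiability, and densities*, Ann. of Math. 125 (1987).

[S] E. M. Stein, *Harmonic Analysis*, Princeton University Press, 1993, Chapter I.

[T1] X. Tolsa, *Rectifiable measures, square functions involving densities, and the Cauchy transform*, Mem. Amer. Math. Soc. 245 (2017).

[T2] X. Tolsa, *Uniform measures and uniform rectifiability*, J. London Math. Soc. 92 (2015).

[TT] X. Tolsa, T. Toro, *Rectifiability via a square function and Preiss' theorem*, Int. Math. Res. Not. (2015).
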